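\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Prym curves, spin curves and zero-cycles]{Prym curves, spin curves and varieties of general type with trivial Chow group of zero-cycles}
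\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Even sets of nodes give rise to two kinds of moduli spaces, those of Prym curves and those of spin curves. We show that zero-cycles and holomorphic forms do not distinguish between the two, although their canonical classes can be arbitrarily far apart. This proves the generalized Bloch conjecture for an infinite series of varieties of general type, which parametrize the even theta characteristics on the curves of a linear system. In particular, for every $k\geq 3$ we obtain a smooth projective variety $X$ with $\CH_0(X)=\Z$ and a generically finite morphism $X\to\PP^{8k+1}$ such that $K_X-(k-2)H$ is $\Q$-effective, $H$ being the hyperplane class. We also show that the moduli space of even spin curves of genus nine, which is of general type, has geometric genus zero.
\end{abstract}

\maketitle

\section{Introduction}

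Let $N_1,\ldots,N_m$ be disjoint $(-2)$-curves on a surface with canonical class $K$, and let $C$ be a smooth curve which misses them. There are two divisibility conditions which leave a trace on $C$:
$$
N_1+\ldots+N_m\sim 2\delta,\qquad K+C-(N_1+\ldots+N_m)\sim 2\delta .
$$
In the first case $\delta_{|C}$ is a two-torsion point of the Jacobian, in the second case it is a theta characteristic. Both occur on K3 surfaces. Garbagnati and Sarti show in \cite{GS} that a K3 surface of Picard number nine with an even set has a N\'eron Severi lattice of type $\mathcal L_{2d}$ or $\mathcal L'_{2d}$. The even set is a relation of the first kind, and the additional classes of $\mathcal L'_{2d}$ are relations of the second kind.

Farkas and Verra \cite{FV1,FV2} made these surfaces a basic tool for studying the moduli spaces $\cR_g$ of Prym curves and $\cS_g^{\pm}$ of spin curves. The birational types of these spaces turn out to be different: $\cR_9$ is uniruled \cite{FV4}, while $\cS_9^+$ is of general type \cite{F}. Our purpose is to show that this difference is invisible to zero-cycles, that in other families of curves it can be made as large as one likes, and to apply this to Bloch's conjecture.

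The generalized Bloch conjecture predicts that a smooth complex projective variety without holomorphic forms of positive degree has $\CH_0=\Z$. This is clear for rationally connected varieties, and the essential case is that of varieties of general type. For surfaces the first examples are due to Inose and Mizukami \cite{IM}; see also \cite{V}, and the recent preprint \cite{O} for all surfaces with $p_g=0$. In higher dimension the conjecture is open. Besides products, the examples we know of are obtained from finite group actions, see Peters \cite{P} and Hu \cite{Hu}. The latter constructs non-product examples of canonical volume four in every dimension $\geq 4$. The varieties below are instead moduli spaces of spin curves, and their canonical class is arbitrarily positive. Our main result is:

\smallskip
{\bf Proposition \ref{main}.} {\it Let $a\geq 3$ be odd, and let $\Lambda$ be a general linear subsystem of codimension $j$ of the system of curves of bidegree $(a,ak)$ on $\PP^1\times\PP^1$, where
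$$
ak+a+2\ \leq\ j\ \leq\ (a+1)k+\tfrac{a+1}{2}.
$$
Then the variety of pairs $(C,\vartheta)$, with $C\in\Lambda$ smooth and $\vartheta$ an even theta characteristic on $C$, is irreducible and has a smooth projective model $X\to\Lambda$ such that

(1) $K_X-(j-ak-a-1)H$ is $\Q$-effective, in particular $X$ is of general type;

(2) $\CH_0(X)=\Z$.}
\smallskip

The range for $j$ is non-empty as soon as $k\geq (a+3)/2$. One consequence is that all the points of a variety can be rationally equivalent, while all the curves through a very general point have arbitrarily large genus (Corollary \ref{genus}). Plane quartics give in the same way a family of sixfolds (Proposition \ref{six}).

In Section \ref{sec:comp} we compare Prym curves and spin curves in an arbitrary family. The comparison rests on the fact that two-torsion points and theta characteristics give isomorphic permutation representations, which goes back to Atiyah \cite{A}, and it is in the spirit of the method of \cite{IM}. As a first application we prove that $\cS_9^+$ has $p_g=0$ and that its group $\CH_0$ is supported on a divisor. We do not prove that this group is $\Z$. In Section \ref{sec:theta} we describe the local structure of Sorger's moduli space \cite{S} of theta characteristics on all the curves of a linear system, including the non-reduced ones. In Section \ref{sec:can} we compute its canonical class and prove that pluricanonical forms extend to a resolution. This is the main technical step. In Section \ref{sec:det} we use determinantal models to show that the corresponding varieties of Prym curves are rationally connected, and in Section \ref{sec:main} we put the results together.

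We work over $\C$. For a smooth quasi-projective variety, $\CH_0$, $h^{p,0}$ and rational connectedness always refer to a smooth projective model.

\section{Prym curves and spin curves}\label{sec:comp}

\begin{defi}
Let $\mathcal C\to B$ be a family of smooth projective curves of genus $g\geq1$ over a smooth irreducible variety. The {\rm Prym cover} $\cR\to B$ parametrizes the line bundles of order two on the fibers. The {\rm spin covers} $\cS^+\to B$ and $\cS^-\to B$ parametrize the even and the odd theta characteristics.
\end{defi}

These covers are finite and \'etale. For a theta characteristic $\vartheta$ and a two-torsion point $\eta$ on the same curve put
$$
q(\vartheta,\eta)=(-1)^{h^0(\vartheta\otimes\eta)+h^0(\vartheta)}.
$$
We recall some facts:
\begin{itemize}
\item The function $q$ is locally constant in families, and $q(\vartheta\otimes\mu,\eta)=q(\vartheta,\eta)e(\mu,\eta)$, where $e$ is the Weil pairing \cite{M}.
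\item The symplectic group acts transitively on the points of order two and on the even theta characteristics. Every curve has an even theta characteristic without sections, since the theta constants do not all vanish.
\item On a smooth connected projective variety $\CH_0$ is generated by the points of any dense open subset, and its subgroup of cycles of degree zero is divisible.
\end{itemize}

\begin{prop}\label{comp}
There is a correspondence $\Gamma$ over $B$ between $\cS^+\sqcup\cS^-$ and $B\sqcup\cR$ such that $\Gamma^*\Gamma_*$ and $\Gamma_*\Gamma^*$ are the multiplication by $4^g$, both on $\CH_0$ and on holomorphic forms. In particular
$$
\CH_0(\cS^+)\oplus\CH_0(\cS^-)\cong\CH_0(B)\oplus\CH_0(\cR)
$$
after inverting $2$, and $h^{p,0}(\cS^+)+h^{p,0}(\cS^-)=h^{p,0}(B)+h^{p,0}(\cR)$ for all $p$.
\end{prop}

\begin{proof}
Identify $B\sqcup\cR$ with the scheme of all two-torsion points. Choose smooth compactifications of the three covers, mapping to a smooth compactification $\bar B$ of $B$. On each connected component $Z$ of $(\cS^+\sqcup\cS^-)\times_B(B\sqcup\cR)$ the function $q$ has a constant value $q(Z)$. Put $\Gamma=\sum q(Z)\,[\bar Z]$.

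Over $B$ this correspondence acts on points and on forms by the square matrix $(q(\vartheta,\eta))$ of size $4^g$. Since the Weil pairing is non-degenerate,
$$
\sum_\eta q(\vartheta,\eta)\,q(\vartheta\otimes\mu,\eta)=\sum_\eta e(\mu,\eta)
$$
is $4^g$ if $\mu$ is trivial and zero otherwise. So the product of the matrix with its transpose, in either order, is $4^g$ times the identity. The points over $B$ generate $\CH_0$, and a form is determined by its restriction over $B$. This proves the statement.
\end{proof}

\begin{cor}\label{crit}
If $\cS^+$ is irreducible and $\cR$ is irreducible and rationally connected, then $\CH_0(\cS^+)=\Z$.
\end{cor}

\begin{proof}
The base $B$ is rationally connected too. Let $z$ be a cycle of degree zero on $\cS^+$. Then $\Gamma_*z$ has degree zero on $B$ and on $\cR$, so it vanishes, and $4^gz=0$. A divisible group killed by $4^g$ is zero.
\end{proof}

\begin{cor}\label{moduli}
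(1) For $g=8,9$ one has $p_g(\cS_g^+)=0$, and $\CH_0(\cS_g^+)$ is supported on a divisor.

(2) For $g=10,11$ one has $p_g(\cR_g)=p_g(\cS_g^+)$.
\end{cor}

\begin{proof}
Take for $B$ the locus in $\mathcal M_g$ of curves without automorphisms. For $g\leq 11$ the space $\cS_g^-$ is uniruled \cite{FV3}, hence so is $B$, and this gives (2). For $g=8,9$ also $\cR_g$ is uniruled \cite{FV2,FV4}, so $p_g(\cS_g^+)=0$. Moreover $\CH_0(B)$ and $\CH_0(\cR_g)$ are supported on ample divisors. Since $\Gamma$ lies over the diagonal of $\bar B$, the group $4^g\CH_0(\cS_g^+)$ is supported over a proper closed subset of $\bar B$. By divisibility it contains all the cycles of degree zero.
\end{proof}

\section{Theta characteristics on the plane and on the quadric}\label{sec:theta}

In this section and in the next one $S$ is $\PP^2$ and $L$ has degree $\geq3$, or $S$ is $\PP^1\times\PP^1$ and both degrees of $L$ are $\geq 2$. We write $K=K_S$. Observe that
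\begin{equation}\label{conn}
L_1\cdot L_2\geq 2\quad\text{whenever } L=L_1+L_2 \text{ with } L_1,L_2 \text{ effective and non-zero.}
\end{equation}
Let $B\subset|L|$ be the set of smooth curves. We assume that the cover $\cS^+\to B$ is irreducible.

Let $\fM$ be the stack of semistable sheaves $F$ of pure dimension one on $S$ with $c_1(F)=L$ and $\chi(F)=0$. Semistability means that every subsheaf has $\chi\leq0$. This is a quotient stack with a projective good moduli space $M$ \cite{HL}, and the Fitting support defines a morphism $M\to|L|$. The stack is smooth, because $\Ext^2(F,F)^\vee=\Hom(F,F\otimes K)=0$. The duality $F\mapsto F^D=\mathcal{E}xt^1(F,K)$ is an involution of $\fM$.

\begin{defi}[cf. \cite{S}]
Let $\fT$ be the stack of pairs $(F,b)$, where $F\in\fM$ and $b:F\to F^D$ is a symmetric isomorphism.
\end{defi}

The sign convention is that a theta characteristic on a smooth curve is symmetric. So over $B$ the stack $\fT$ is a $\{\pm1\}$-gerbe over $\cS^+\sqcup\cS^-$. Its moduli space was constructed by Sorger. We need the following local description.

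\begin{prop}\label{local}
The stack $\fT$ is a smooth quotient stack with a projective good moduli space $T$. Each point of $T$ is represented by a pair $(F,b)$ with $F$ polystable. \'Etale locally on $T$ around this point, $\fT\to T$ is isomorphic to $[N/G]\to N\git G$ around the origin. Here $G=\Aut(F,b)$ is reductive, and $N$ is the invariant part of $\Ext^1(F,F)$ under the involution defined by $b$.
\end{prop}

\begin{proof}
The morphism $\fT\to\fM$ is affine. So $\fT$ is a quotient stack and has a good moduli space $T$, which is affine over $M$.

Let $F\cong F^D$ be polystable and put $V=\Ext^1(F,F)$, $G'=\Aut(F)$. The stabilizer of $F$ in the quotient of $\fM$ by the duality is the reductive group $\tilde G=G'\sqcup\operatorname{Isom}(F,F^D)$. The symmetric isomorphisms are the involutions $\sigma\in\tilde G\setminus G'$, and they form finitely many closed conjugacy classes. By the slice theorem \cite{AHR} the quotient of $\fM$ is isomorphic to $[V/\tilde G]$, \'etale locally on its moduli space. Under this isomorphism $\fT$ becomes
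$$
\bigsqcup_{\sigma}\ [V^\sigma/G'^{\,\sigma}],
$$
with one term for each $G'$-conjugacy class. This is smooth. By a theorem of Luna \cite{L} the maps $V^\sigma\git G'^{\,\sigma}\to V\git\tilde G$ are finite, so $T$ is finite over $M$, hence projective. These maps are homogeneous, so only the origins lie over the origin.
\end{proof}

Let $\fT^+$ and $T^+$ be the connected components containing $\cS^+$. They are irreducible, and $T^+$ is a projective model of $\cS^+$. Let $\cF$ be the universal sheaf on $S\times\fT^+$ and let $p$ be the projection to $\fT^+$. Tensor products and symmetric powers are derived.

\begin{lemma}\label{tangent}
The tangent complex of $\fT^+$ is $Rp_*(\Sym^2\cF\otimes K^{-1})$.
\end{lemma}

\begin{proof}
The tangent complex is the invariant part of $Rp_*(\cF^\vee\otimes\cF)[1]$. The form $b$ identifies $\cF^\vee[1]$ with $\cF\otimes K^{-1}$, and the involution becomes, up to sign, the exchange of the factors of $\cF\otimes\cF$. So the invariant part is given by $\Sym^2$ or by $\bigwedge^2$. For a one-dimensional sheaf $F$ with $\chi(F)=0$ and $c_1(F)=D$ one has $\ch(F)=e^{K/2}D$, and Riemann--Roch gives
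\begin{equation}\label{chi}
\chi(\Sym^2F\otimes K^{-1})=\frac{D^2-K\cdot D}{2},\qquad \chi({\textstyle\bigwedge^2}F\otimes K^{-1})=\frac{D^2+K\cdot D}{2}.
\end{equation}
For $D=L$ only the first number is equal to $\dim|L|=\dim\fT^+$.
\end{proof}

We call a representation {\it orthogonal} if it has an invariant non-degenerate quadratic form.

\begin{lemma}\label{orth}
At every point of $T^+$ the representation $N$ of $G$ is orthogonal. Write $N=N^G\oplus N'$. If $G\neq\{\pm1\}$, then $\dim N'\geq2$.
\end{lemma}

\begin{proof}
Let $\gamma\in G$ be semisimple, with eigensheaves $F_\lambda$. These are direct summands of $F$, so $\chi(F_\lambda)=0$. Put $D(\gamma)=\sum_\lambda\lambda\,c_1(F_\lambda)$. Let $\mathfrak g$ be the Lie algebra of $G$. By Lemma \ref{tangent} and \eqref{chi} the trace of $\gamma$ on the virtual representation $N-\mathfrak g$ is
\begin{equation}\label{trace}
\tfrac12 D(\gamma)^2-\tfrac12K\cdot D(\gamma^2).
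\end{equation}

Let $\ell$ be a general line of $\PP^2$, or a general member of a ruling of $\PP^1\times\PP^1$. The representation $W=H^0(F_{|\ell})$ has character $D(\gamma)\cdot\ell$. Identify $K_{|\ell}$ with $\omega_\ell$ near the support of $F_{|\ell}$. Then $b$ and duality on $\ell$ give an invariant non-degenerate symmetric form on $W$. By \eqref{trace}, on the plane
$$
N-\mathfrak g=2\Sym^2W-{\textstyle\bigwedge^2}W .
$$
On the quadric, with $W_1$, $W_2$ given by the two rulings,
$$
N-\mathfrak g=W_1\otimes W_2+\sum_{i=1,2}\big(\Sym^2W_i-{\textstyle\bigwedge^2}W_i\big).
$$
Since $\mathfrak g$ is orthogonal, $N$ is a difference of orthogonal representations. So $N$ is self-dual and every irreducible symplectic representation has even multiplicity in it. This means that $N$ is orthogonal.

The generic stabilizer on $\fT^+$ is $\{\pm1\}$, so $G/\{\pm1\}$ acts faithfully on $N'$. Assume $G\neq\{\pm1\}$ and $\dim N'\leq1$. Then $G$ has order four and contains an element $\gamma$ which acts on $N$ as a reflection, with $\gamma^2=\pm1$. If $\gamma^2=-1$ the two eigensheaves are isotropic, and scaling them by $t$ and $t^{-1}$ gives $\C^*\subset G$, which is not the case. So $F=F_1\oplus F_{-1}$. By \eqref{trace} the $(-1)$-eigenspace of $\gamma$ on $N$ has dimension $c_1(F_1)\cdot c_1(F_{-1})$. This is at least two by \eqref{conn}, a contradiction.
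\end{proof}

\section{The canonical class}\label{sec:can}

Let $H$ be the pull back of the hyperplane class of $|L|$, and put
$$
c=\frac{K^2-K\cdot L}{2}-3 .
$$
So $c=\frac32(d+1)$ for plane curves of degree $d$, and $c=a+n+1$ for curves of bidegree $(a,n)$. The line bundle $(\det Rp_*\cF)^{-1}$ has a canonical section, which vanishes where $H^0(F)\neq0$. The general even theta characteristic has no sections, so its zero scheme is an effective divisor $\Theta$ on $\fT^+$.

\begin{prop}\label{class}
In $\operatorname{Pic}(\fT^+)\otimes\Q$ one has $K_{\fT^+}=4\Theta-cH$.
\end{prop}

\begin{proof}
We use the Grothendieck--Riemann--Roch theorem for smooth quotient stacks \cite{EG}. Write $\ch(\cF)=e^{K/2}u$. The isomorphism $\cF\cong\cF^\vee\otimes K[1]$ shows that $u=u_1+u_3+\ldots$ has only terms of odd degree. The Fitting support of $\cF$ is the pull back of the universal curve, so $u_1=L+H$. Put $t=p_*u_3$ and let $o$ be the class of a point of $S$, so that $\operatorname{td}(S)=1-K/2+o$.

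Since $e^{K/2}\operatorname{td}(S)=1+(1-K^2/8)\,o$, we have
$$
-\Theta=c_1(Rp_*\cF)=t+\Big(1-\frac{K^2}{8}\Big)H .
$$
In $K$-theory $\Sym^2\cF=\frac12(\cF^2+\psi^2\cF)$, where $\psi^2$ is the Adams operation. So
$$
\ch(\Sym^2\cF\otimes K^{-1})=u_1+\tfrac12u_1^2+4u_3+\ldots
$$
By Lemma \ref{tangent}
$$
-K_{\fT^+}=p_*\Big(u_1o-\frac K4u_1^2+4u_3\Big)=\Big(1-\frac{K\cdot L}{2}\Big)H+4t .
$$
Eliminating $t$ gives the formula.
\end{proof}

{\bf Remark.} This is an analogue of the decomposition of the canonical class of $\overline{\cS}{}_g^+$ by means of the theta-null divisor in \cite{F}. It does not yet say anything about a smooth model, since the curves in $|L|$ can be very singular and the groups $G$ can be infinite. The next proposition deals with all the singularities at once.

\begin{prop}\label{extend}
Let $X\to T^+$ be a resolution of singularities and let $m\geq1$. Every section of $\omega_{\fT^+}^{\otimes 2m}$ over an open subset of $T^+$ defines a regular $2m$-canonical form on the preimage of this subset in $X$.
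\end{prop}

\begin{proof}
Let $E\subset X$ be a prime divisor. We use the local model $[N/G]\to Y=N\git G$ at a general point of the image of $E$, and we omit the \'etale base change from the notation. Since the point is general, the stabilizer does not become smaller along the image of $E$. So this image is contained in $N^G\times\{0\}\subset N^G\times(N'\git G)=Y$.

The canonical bundle of $[N/G]$ has fiber $\det N^\vee\otimes\det\mathfrak g$. Let $\Omega$ be a constant generator. As a differential form on $N$, it is the contraction of the volume form with the vector fields given by a basis of $\mathfrak g$. By Lemma \ref{orth}, $G$ acts on $\Omega$ through a character with values $\pm1$. Let $G_0$ be its kernel. Then $\Omega^2$ is a rational bicanonical form on $Y$, and every section of $\omega^{\otimes2m}$ is the product of $\Omega^{2m}$ with a regular function on $Y$. So we have to prove
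$$
\ord_E(\Omega^2)\geq0 .
$$
If $G=\{\pm1\}$ then $Y=N$ is smooth and this is clear.

Otherwise, by Lemma \ref{orth}, there is an invariant quadratic form $Q$ on $N'$ of rank at least two. It is a function on $Y$ which vanishes on the image of $E$, so $\ord_E(Q)\geq1$. Consider
$$
\tilde N=\{z^2=Q\}\subset N\times\C,\qquad \tilde Y=\tilde N\git G_0 ,
$$
where $G_0$ acts trivially on $z$. The variety $\tilde N$ is a quadric cone of rank at least three, so it has rational singularities. By Boutot's theorem \cite{Bo} the quotient $\tilde Y$ has rational singularities too. It is finite over $Y$.

The volume form of $N$ divided by $z$ generates $\omega_{\tilde N}$, hence $\Omega/z$ is regular on the smooth locus of $\tilde N$. It is $G_0$-invariant and it is the pull back of a rational form $\alpha$ of top degree on $\tilde Y$. We claim that $\alpha$ has no poles on $\tilde Y$. In fact $\tilde N\to\tilde Y$ is surjective, so every prime divisor $D\subset\tilde Y$ is dominated by a prime divisor $D'\subset\tilde N$. A form with a simple pole along $D$ pulls back to a form with a non-zero residue along $D'$. So a pole of $\alpha$ along $D$, of any order, would give a pole of $\Omega/z$ along $D'$.

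Since the singularities of $\tilde Y$ are rational, $\alpha$ is regular on every resolution of $\tilde Y$. Let $\tilde E$ be a divisor over $\tilde Y$ which lies over $E$, with ramification index $r$. Then
$$
0\leq\ord_{\tilde E}(\alpha^2)=r\,\ord_E(\Omega^2/Q)+2(r-1).
$$
So the integer $\ord_E(\Omega^2/Q)$ is bigger than $-2$, and we obtain $\ord_E(\Omega^2)\geq\ord_E(Q)-1\geq0$.
\end{proof}

For a linear subspace $\Lambda\subset|L|$ we denote by $\cS^+_\Lambda$ and $\cR_\Lambda$ the restrictions of the covers to $\Lambda\cap B$.

\begin{cor}\label{gt}
Let $\Lambda\subset|L|$ be a general subspace of codimension $j$ and of positive dimension. Then $\cS^+_\Lambda$ is irreducible and has a smooth projective model $X_\Lambda\to\Lambda$ on which $K_{X_\Lambda}-(j-c)H$ is $\Q$-effective. If $j>c$ then $X_\Lambda$ is of general type.
\end{cor}

\begin{proof}
Let $X$ be a projective resolution of $T^+$. By Proposition \ref{class} some even multiple of $K_{\fT^+}+cH$ has a non-zero section. The line bundle $H$ is locally trivial on $T^+$, so by Proposition \ref{extend} the divisor $K_X+cH$ is $\Q$-effective. By Bertini's theorems the preimage $X_\Lambda\subset X$ of $\Lambda$ is smooth and irreducible, and it is not contained in the support of this divisor. By adjunction $K_{X_\Lambda}=(K_X+jH)_{|X_\Lambda}$. Finally $H$ is big on $X_\Lambda$, since $X_\Lambda\to\Lambda$ is generically finite.
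\end{proof}

\section{Determinantal models}\label{sec:det}

From now on $L=aA$, and we are in one of the following cases. We put $h=h^0(A)$.
$$
\begin{array}{c|c|c|c|c|c}
S&A&a&h&\dim|L|&c\\
\hline
\PP^1\times\PP^1&\cO(1,k),\ k\geq1&\text{odd},\ \geq3&2k+2&a(a+1)k+a&ak+a+1\\
\PP^2&\cO(2)&2&6&14&15/2
\end{array}
$$
In both cases $(a-1)A$ is divisible by two, while $K+L$ is very ample and not divisible by two. Cr\'etois and Lang \cite[Theorem 2]{CL} prove that the monodromy of an ample linear system on a smooth toric surface is the whole symplectic group, if the curves are not hyperelliptic and $K+L$ has no root of even order. So $\cR$ and $\cS^+$ are irreducible.

Let $\MM_a$ be the vector space of symmetric $a\times a$ matrices with entries in $H^0(A)$. Let $\MM_a^\circ$ be the open set of the matrices $P$ such that $C=\{\det P=0\}$ is a smooth curve. It is non-empty by Bertini's theorem, because the symmetric matrices of corank two have codimension three. As in \cite{Be}, a matrix $P\in\MM_a^\circ$ defines a line bundle $\cG$ on $C$ by
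\begin{equation}\label{res}
0\longrightarrow\cO_S(-A)^{a}\stackrel{P}{\longrightarrow}\cO_S^{a}\longrightarrow\cG\longrightarrow0 .
\end{equation}
The adjugate matrix $\adj(P)$ has rank one at each point of $C$. It gives an isomorphism $\cG^{\otimes2}\cong\cO_C((a-1)A)$, under which $\adj(P)_{|C}=(s_is_l)$, where $s_1,\ldots,s_a$ are the sections of $\cG$ given by \eqref{res}. Put $\eta=\cG(-\frac{a-1}{2}A)$. By \eqref{res} we have $H^0(\eta)=0$, so $\eta$ has order exactly two. We obtain a morphism $\MM_a^\circ\to\cR$.

\begin{lemma}\label{dom}
The morphism $\MM_a^\circ\to\cR$ is dominant.
\end{lemma}

\begin{proof}
The sections $s_i$ are a basis of $H^0(\cG)$, and the restriction of $H^0((a-1)A)$ to $C$ is injective. So $(C,\eta)$ and this basis determine $\adj(P)$, and hence $P$, up to a scalar. Thus each fiber is contained in one orbit of $GL_a$ and has dimension at most $a^2$. In both cases $\binom{a+1}{2}h-a^2=\dim|L|$, and $\cR$ is irreducible of this dimension.
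\end{proof}

\begin{prop}\label{rc}
Let $\Lambda\subset|L|$ be a general subspace of codimension $j$, where
$$
0<2(j-h)<(a-1)(h-1).
$$
Then $\cR_\Lambda$ is irreducible and rationally connected.
\end{prop}

\begin{proof}
The inequality implies $\dim\Lambda>0$. Let $\hat\Lambda\subset H^0(L)$ be the cone over $\Lambda$ and put $Z=\{P\in\MM_a^\circ:\det P\in\hat\Lambda\}$. By Lemma \ref{dom} and Bertini's theorem, $Z$ and $\cR_\Lambda$ are irreducible and $Z$ dominates $\cR_\Lambda$. We show that $Z$ is rationally connected. Write
$$
P=\begin{pmatrix}P'&v\\ {}^tv&w\end{pmatrix},\qquad \det P=w\det P'-{}^tv\,\adj(P')\,v ,
$$
and consider the projection $P\mapsto P'\in\MM_{a-1}$.

Fix $P'\in\MM_{a-1}^\circ$, with curve $C'$ and line bundle $\cG'$, and let $\Lambda$ be general. Put
$$
U=H^0(L)/\det P'\cdot H^0(A)\ \subset\ H^0(C',L).
$$
Since $j>h$, the space $\hat\Lambda$ meets $\det P'\cdot H^0(A)$ only in zero, and its image $\bar\Lambda$ is a general subspace of $U$ of codimension $j-h$. So for a given $v$ there is at most one $w$ with $\det P\in\hat\Lambda$. There is one if and only if the restriction of ${}^tv\adj(P')v$ to $C'$ lies in $\bar\Lambda$, and then $w$ depends polynomially on $v$.

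This restriction is $\bar v^2$, where $\bar v$ is the image of $v$ in the exact sequence
$$
0\longrightarrow\C^{a-1}\longrightarrow H^0(A)^{a-1}\longrightarrow H^0(\cG'(A))\longrightarrow0 .
$$
The last space has dimension $(a-1)(h-1)$. Since $C'$ is reduced, the quadrics defining the map $\bar v\mapsto\bar v^2$ have no base points. By Bertini's theorem the condition $\bar v^2\in\bar\Lambda$ defines a smooth complete intersection of $j-h$ quadrics in $\PP^{(a-1)(h-1)-1}$. By the hypothesis it is a Fano variety of positive dimension, hence it is rationally connected \cite{KMM}. The set of all $(v,w)$ with $\det P\in\hat\Lambda$ is the product of $\C^{a-1}$ with the affine cone over this variety, so it is irreducible and rationally connected.

The variety of pairs $(P,\Lambda)$ with $0\neq\det P\in\hat\Lambda$ is irreducible, and we have just seen that it dominates the variety of pairs $(P',\Lambda)$. So the same holds for its open subset where $P\in\MM_a^\circ$. Hence for general $\Lambda$ the map $Z\to\MM_{a-1}$ is dominant, and its general fiber is rationally connected. The base is a vector space, so $Z$ is rationally connected by \cite{GHS}.
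\end{proof}

\section{Varieties of general type with trivial Chow group}\label{sec:main}

By Corollary \ref{gt} the spin cover is of general type when $j>c$. By Proposition \ref{rc} the Prym cover can still be rationally connected for such $j$.

\subsection{The case of curves of bidegree $(a,ak)$}

\begin{prop}\label{main}
Let $a\geq 3$ be odd, and let $\Lambda$ be a general linear subsystem of codimension $j$ of the system of curves of bidegree $(a,ak)$ on $\PP^1\times\PP^1$, where
$$
ak+a+2\ \leq\ j\ \leq\ (a+1)k+\tfrac{a+1}{2}.
$$
Then $\cS^+_\Lambda$ is irreducible and has a smooth projective model $X\to\Lambda$ such that

(1) $K_X-(j-ak-a-1)H$ is $\Q$-effective, in particular $X$ is of general type;

(2) $\CH_0(X)=\Z$.
\end{prop}

\begin{proof}
Here $c=ak+a+1<j$, so the irreducibility and (1) follow from Corollary \ref{gt}. We have $j>h=2k+2$ and
$$
2(j-h)\leq(a-1)(2k+1)-2<(a-1)(h-1).
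$$
So $\cR_\Lambda$ is rationally connected by Proposition \ref{rc}, and (2) follows from Corollary \ref{crit}.
\end{proof}

\begin{cor}\label{genus}
For every $k\geq3$ there is a smooth projective variety $X$ of general type and of dimension $n=8k+1$, with $\CH_0(X)=\Z$, such that
\begin{itemize}
\item every curve through a very general point of $X$ has geometric genus at least $k/2$;
\item the volume of $K_X$ is at least $2^{g-1}(2^g+1)(k-2)^n$, where $g=6k-2$.
\end{itemize}
\end{cor}

\begin{proof}
Take $a=3$ and $j=4k+2$. Then $K_X-(k-2)H$ is $\Q$-effective, and $H^n$ is the number of even theta characteristics in genus $g$. This gives the bound for the volume. A curve $D$ through a very general point moves in a covering family of curves of the same geometric genus $g(D)$. So $2g(D)-2\geq K_X\cdot D\geq(k-2)H\cdot D\geq k-2$.
\end{proof}

\subsection{The case of plane quartics}

\begin{prop}\label{six}
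Let $\Lambda\cong\PP^6$ be a general six-dimensional linear system of plane quartics. The cover of $\Lambda$ of degree $36$ given by the even theta characteristics is a sixfold of general type with $\CH_0=\Z$.
\end{prop}

\begin{proof}
Here $j=8>c=15/2$ and $2(j-h)=4<5=(a-1)(h-1)$. We apply Corollary \ref{gt}, Proposition \ref{rc} and Corollary \ref{crit}.
\end{proof}

The first cases are the following:
$$
\begin{array}{c|c|c|c|c}
\text{curves}&\text{genus}&j&\dim X&j-c\\
\hline
\text{plane quartics}&3&8&6&1/2\\
\text{bidegree }(3,9)&16&14&25&1\\
\text{bidegree }(3,12)&22&17&34&1\\
\text{bidegree }(3,12)&22&18&33&2\\
\text{bidegree }(5,20)&76&27&98&1
\end{array}
$$

{\bf Remark.} By Proposition \ref{comp} none of these varieties has a non-zero holomorphic form of positive degree, so they are all cases of the generalized Bloch conjecture. For $\cS_9^+$ the same proposition shows that $\CH_0(\cS_9^+)=\Z$ would follow from $\CH_0(\cR_9)=\Z$.

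\end{document}
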